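\documentclass[12pt]{amsart}
\usepackage{amssymb,stmaryrd}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\KW}{\mathsf{KW}}
\newcommand{\gs}[1]{\llbracket #1\rrbracket}

\begin{document}

\title[Calabi--Yau threefolds at Argyres--Douglas points]
{Gromov--Witten invariants of Calabi--Yau threefolds at Argyres--Douglas points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
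When a Calabi--Yau threefold has two or more K\"ahler parameters, its mirror can acquire an $A_k$ singularity at singular points of the discriminant. We describe the Gromov--Witten partition function near such points, exactly and in all genera, for anticanonical hypersurfaces in smooth toric Fano fourfolds. It is the topological recursion partition function of the curve $y^2=x^{k+1}+\cdots$, integrated over its couplings against a holomorphic weight. In particular, at a cusp of the discriminant the Gromov--Witten theory of the compact threefold has a double scaling limit governed by the first Painlev\'e equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

For the quintic threefold, the holomorphic anomaly equations of \cite{BCOV} were proven in \cite{CGL,GJR}, and the conifold gap of \cite{HKQ} was proven in \cite{CGYZ}. Much less is known for compact threefolds with several K\"ahler parameters. Lho \cite{Lho} studied geometries with two parameters after restriction to a line in the parameter space.

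A second parameter brings a new kind of singularity. The discriminant can have singular points at which several cycles with nonzero intersection numbers vanish together. These are the points of Argyres and Douglas \cite{AD}. No frame contains all of their vanishing cycles, so the gap condition has no direct analogue there. In this paper we find the statement which replaces it, and prove it in all genera.

\subsection{Hypersurfaces in toric fourfolds}
Let $Y$ be a smooth toric Fano fourfold of Picard rank $h$, and let $X\subset Y$ be a smooth anticanonical divisor. Then $X$ has $h$ K\"ahler parameters. Let $W_Q$, for $Q\in(\CC^*)^h$, be the Laurent polynomial mirror to $Y$. The mirror of $X$ is the family
$$\{W_Q=w\}\subset(\CC^*)^4,\qquad (Q,w)\in\cB=(\CC^*)^h\times\CC .$$
Denote by $\cD\subset\cB$ the locus of singular members. The $I$-function of $X$ is a multivalued map $\Pi$ from $\cB\setminus\cD$ to a Lagrangian cone in the symplectic space $(H,\omega)$, where $H=H^{\mathrm{ev}}(X)$. Its components $\Pi_\gamma=\omega(\gamma,\Pi)$ are the periods of the mirror.

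A \emph{frame} is a Lagrangian subspace $P\subset H$. It is \emph{admissible} at a point if the periods $\Pi_\gamma$, $\gamma\in P$, give local coordinates there. Write $\Pi=a_0(1+T+\cdots)$, where $T\in H^2(X)$ is the mirror map, and let $\mathsf{F}_g(T)$ be the genus $g$ Gromov--Witten potential of $X$. For the frame $P_0=H^4(X)\oplus H^6(X)$ set
\begin{equation}\label{GW}
F_g^{P_0}=a_0^{2-2g}\,\mathsf{F}_g(T)+\delta_{g,1}\Big(1-\frac{\chi(X)}{24}\Big)\log a_0 .
\end{equation}
In any other admissible frame, the partition function
$$Z^P=\exp\sum_{g\ge0}\hbar^{2g-2}F_g^P$$
is the formal Fourier transform of $Z^{P_0}$; see Section \ref{SecW}. By Theorem \ref{Gap} below, the $F_g^P$ continue analytically over $\cB\setminus\cD$.

\subsection{Argyres--Douglas points}\label{SecIntroAD}
Let $k\ge2$. We call $b_0\in\cD$ an \emph{Argyres--Douglas point of type $A_k$} if
\begin{enumerate}
\item[(a)] the mirror over $b_0$ has exactly one singular point, this point has type $A_k$, and $\cB$ unfolds it versally;
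\item[(b)] the periods invariant under the local monodromy restrict to an immersion of the $A_k$ stratum at $b_0$.
\end{enumerate}
The local Torelli condition (b) follows from (a) when $k=h$, and so for every cusp of a model with two parameters. The blow-up of a quintic with a triple point is an example; see Section \ref{SecEx}.

The local model is the family of curves of genus $l=\lfloor k/2\rfloor$,
$$\Sigma_c:\quad y^2=x^{k+1}+c_{k-1}x^{k-1}+\dots+c_0,\qquad c\in\CC^k .$$
The expansion of $y\,dx$ at infinity gives polynomial coordinates on $\CC^k$. These are the couplings $t=(t_1,\dots,t_l)$, the residue $m$ (present only for odd $k$), and the Coulomb parameters $u=(u_1,\dots,u_l)$ conjugate to $t$. The topological recursion \cite{EO} attaches to $\Sigma_c$ a partition function
$$Z^{\TR}(a,m,t)=\exp\sum_{g\ge0}\hbar^{2g-2}F_g^{\TR},$$
where $a=(a_1,\dots,a_l)$ are the $A$-periods of $y\,dx$.

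Let $V\subset H$ be the span of the cycles which vanish at $b_0$. We use frames $P=P'\oplus P''$. Here $P''$ is a general maximal isotropic subspace of $V^\perp$, fixed once and for all, and $P'\subset V$ is isotropic of dimension $l$. Denote by $a$ the periods over $P'$ and by $s$ the periods over $P''$. The functions $s$ are holomorphic at $b_0$.

\begin{Thm}\label{Main}
Near an Argyres--Douglas point $b_0$ of type $A_k$, the following hold.
\begin{enumerate}
\item[(i)] There is a submersion $c:(\cB,b_0)\to(\CC^k,0)$ such that the periods of $\Pi$ over $V$ are the periods of $y\,dx$ on $\Sigma_c$. For odd $k$, the residue $m$ is one of the periods $s$. The functions $(u,s)$ are coordinates at $b_0$.
\item[(ii)] There are functions $R_g(u,s)$, $g\ge0$, holomorphic at $b_0$ and independent of $P'$, such that
\begin{equation}\label{Fact}
Z^P(a,s)=\iint \exp\Big(\sum_{g\ge0}\hbar^{2g-2}R_g(u,s)-\frac{u\cdot t}{\hbar^2}\Big)\,Z^{\TR}(a,m,t)\,dt\,du .
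\end{equation}
\end{enumerate}
\end{Thm}

The integral in \eqref{Fact} is a formal stationary phase expansion, so each genus is a finite sum over graphs. The identity holds at every point off $\cD$ where the frame is admissible for both $X$ and $\Sigma_c$. It is understood up to a constant factor and a genus zero term depending only on $s$. Symbolically,
$$Z^P=\exp\Big(\sum_{g\ge0}\hbar^{2g-2}R_g(\hbar^2\partial_t,s)\Big)\,Z^{\TR}\,\Big|_{t=0}.$$
Thus all singular terms of all the $F_g^P$ at $b_0$ come from the universal function $Z^{\TR}$. The threefold enters only through one holomorphic function in each genus. The leading terms give a double scaling limit.

\begin{Cor}\label{DS}
Fix $c\in\CC^k$ with $\Sigma_c$ smooth, and choose $P'$ admissible for $\Sigma_c$. Let $b_\epsilon\to b_0$ be points over $(\epsilon^{k+1-j}c_j)_j$. Then for $g\ge2$,
$$\lim_{\epsilon\to0}\ \epsilon^{(k+3)(g-1)}F_g^P(b_\epsilon)=F_g^{\TR}(\Sigma_c).$$
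\end{Cor}

For $k=2$, the discrete Fourier transform of $Z^{\TR}$ in $a$ is the two-parameter formal $\tau$-function of Painlev\'e I, by a theorem of Iwaki \cite{Iw}. So the Gromov--Witten potentials of $X$ at a cusp converge to the Painlev\'e I free energies.

Scaling limits of this kind have been studied for local curves \cite{CGMPS} and for spectral curves and matrix models \cite{EO,GG,IILZ}. Formula \eqref{Fact} is an analogue, at finite distance, of the expansion of compact partition functions in Wilson loops proposed in \cite{HKKW}. We do not treat singularities of type $D$ and $E$, and all statements are formal in $\hbar$.

\subsection{The conifold divisor}
For $k=1$ there are no couplings, and \eqref{Fact} becomes the conifold gap. We need this case as an input. A general point of $\cD$ has one vanishing cycle $\delta$. If $\delta\in P$, the periods over $P$ are holomorphic there, so admissibility still makes sense.

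\begin{Thm}\label{Gap}
For the Gromov--Witten theory of $X$, the following hold.
\begin{enumerate}
\item[(i)] The series $F_g^P$ converge and continue over $\cB\setminus\cD$. The continuation depends only on the point and the frame, and is holomorphic wherever the frame is admissible.
\item[(ii)] Let $P\ni\delta$ be admissible at a general point of $\cD$. For a constant multiple $\tau$ of $\Pi_\delta$ we have, modulo holomorphic functions,
\begin{equation}\label{gap}
F_0^P=\tfrac12\tau^2\log\tau,\quad F_1^P=-\tfrac1{12}\log\tau,\quad F_g^P=\frac{B_{2g}}{2g(2g-2)}\,\tau^{2-2g}\quad(g\ge2).
\end{equation}
\end{enumerate}
\end{Thm}

The proof uses localization on the deformation to the normal cone of $X$, which is the master space of Fan and Lee \cite{FL}. Two of its steps have counterparts in the proof of the gap for the quintic by Chang, Guo, You and Zhang \cite{CGYZ}. The Calabi--Yau vertex is decoupled by a degree argument, and the remaining vertex is described by a Laplace transform.

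\subsection{Plan of the paper}
Section 1 recalls changes of frame and the periods of the mirror. Section 2 contains the genus zero theory of the master space. Theorem \ref{Gap} is proven in Section 3. Theorem \ref{Main} and Corollary \ref{DS} are proven in Section 4.

\subsection{Notations}
We write $X$ also for the class $-K_Y$. The toric divisors of $Y$ are $D_j$, and $N=\dim H^*(Y)$. The coordinates $Q$ correspond to a nef basis $p$ of $H^2(Y,\mathbb{Z})$. Set
$$[D]_n=\frac{\prod_{i\le n}(D-iz)}{\prod_{i\le0}(D-iz)} .$$
Genus one potentials are taken up to constants, and genus zero potentials up to quadratic terms.

\section{Wave functions and B-model}\label{SecW}

\subsection{Graph sums}
We use Givental's formalism in the geometric form of \cite{CI}. Let $\sT$ be a Lagrangian subspace of a finite dimensional symplectic space, or of a loop space with Givental's form. A \emph{system of correlators} on $\sT$ is a collection $C$ of symmetric multilinear forms $C_{g,n}$ for $2g-2+n>0$. In the loop case each form depends on finitely many coefficients in $z$.

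For a symmetric bivector $\Delta$ on $\sT$, let $\Delta\cdot C$ be the sum over connected stable graphs with $C$ at the vertices and $\Delta$ on the edges, weighted by $1/|\mathrm{Aut}|$. Then
$$\Delta_1\cdot(\Delta_2\cdot C)=(\Delta_1+\Delta_2)\cdot C .$$

A \emph{polarization} is a Lagrangian complement $\cP$ of $\sT$. For a linear form $\xi$ on $\sT$, let $v_\cP(\xi)\in\cP$ be the vector with $\omega(v_\cP(\xi),\cdot)|_\sT=\xi$. To pass from $\cP$ to $\cP'$ means to replace $C$ by $\Delta\cdot C$, where the \emph{propagator} $\Delta$ is given by
\begin{equation}\label{prop}
\Delta(\xi)=v_{\cP'}(\xi)-v_\cP(\xi).
\end{equation}
Givental's $R$-matrix action is a special case.

\subsection{Wave functions}
Let $\Pi$ be a Lagrangian section of a flat symplectic bundle. For an admissible frame $P$, let $F_0^P$ be the generating function of its image. A \emph{wave function} assigns holomorphic functions $F_g^P$, $g\ge1$, to each local flat frame on the locus where it is admissible. The derivatives $\partial^nF_g^P$ in the period coordinates form a system of correlators on the tangent space. We require the systems of two frames to be related by \eqref{prop}.

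This rule is the stationary phase expansion of the Fourier transform of $Z^P$. It is the integrated form of the holomorphic anomaly equations \cite{Wi,ABK}. Theorem \ref{Gap}(i) says that \eqref{GW} extends to a wave function on $\cB\setminus\cD$.

\subsection{Periods}\label{SecPer}
By the mirror theorem \cite{Gi1}, the series
$$\Pi(Q,w)=\sum_\beta Q^{p+\beta}\,w^{-1-X-X\cdot\beta}\,\frac{[X]_{X\cdot\beta}}{\prod_j[D_j]_{D_j\cdot\beta}}\bigg|_{z=-1}\in H$$
parametrizes the cone with generating function $F_0^{P_0}$. It is homogeneous of degree $-1$ for the scaling of $\cB$ in which $w$ has weight $1$ and $Q^\beta$ has weight $X\cdot\beta$.

By \cite[Section 6]{Ir1}, the functions $\Pi_\gamma$ are exactly the integrals of $d\log x/dW_Q$ over combinations of vanishing cycles of the mirror, and $\omega$ is a constant multiple of the intersection form. As $Y$ is Fano, the family is locally trivial off $\cD$.

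For general $Q$, the function $W_Q$ has $N$ nondegenerate critical points. Their values $v_1,\dots,v_N$ are distinct, since $dv_i$ determines the critical point. A \emph{general point} of $\cD$ will mean a point over such a $Q$. Near $w=v_i$, the vanishing period $\Pi_{\delta_i}$ is $w-v_i$ times a unit. Every period is a constant multiple of $\Pi_{\delta_i}\log(w-v_i)$ plus a holomorphic function.

\section{Genus zero theory}

\subsection{The master space}
Let $M$ be the blow-up of $Y\times\mathbb{A}^1$ along $X\times0$, with exceptional divisor $E$. Let $\CC^*$ act on $\mathbb{A}^1$ with weight $\lambda$. There are two fixed components.
\begin{itemize}
\item The strict transform $Y_0$ of $Y\times0$ has normal weight $\lambda-X$.
\item A copy of $X$ in $E$ has normal weights $\lambda$ and $X-\lambda$.
\end{itemize}
They are joined by the fibres of $E\to X$. We use Novikov variables $\rho^\beta$ for curves in $Y_0$ and $q$ for a fibre. The class $\rho^\beta q^n$ has anticanonical degree $n$. A curve of class $\beta$ in the fixed copy of $X$ has class $\rho^\beta q^{X\cdot\beta}$. Set
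\begin{equation}\label{spec}
\lambda=-1,\qquad Q^\beta=\rho^\beta q^{X\cdot\beta},\qquad w=1-q .
\end{equation}

The space $M$ is a nef hypersurface of class $X$ in the blow-up of the zero section of $\cO_Y(X)\oplus\cO_Y$. By \cite{Gi1,CK}, its $I$-function is
$$\mathbf{I}=\rho^{-\frac pz}q^{-\frac{X-E}z}\sum_{\beta,n}\frac{\rho^\beta q^n\,[X]_{X\cdot\beta}}{[X-E]_n\,[\lambda-E]_{n-X\cdot\beta}\,[E]_{X\cdot\beta-n}\prod_j[D_j]_{D_j\cdot\beta}} .$$
The mirror map is $\mathbf{t}=p\log\rho+(X-E)\log q+f(\rho)(\lambda-E)$, with $f$ convergent. Let $C^M$ be the system of ancestor correlators of $M$ at $\mathbf{t}$. It is defined on
$$\Lambda=H^*_{\CC^*}(M)|_{\lambda=-1}[[z]] .$$
For a vector field $\partial$ set $\nabla_\partial=-z\partial+(\partial\mathbf{t})*$. If $\sL$ is a polynomial in $z$ and the operators $-z\partial$, with holomorphic coefficients, we let it act on $\Lambda$ through $\nabla$. The fundamental solution sends $\sL1$ to $\sL\mathbf{I}$.

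\begin{Lemma}\label{conv}
Each correlator of $C^M$ is a polynomial in $q$ with coefficients holomorphic near $\rho=0$. For small $\rho$ and all $q$, every even class has the form $\sL1$.
\end{Lemma}

\begin{proof}
By the descendant--ancestor relation it suffices to treat descendants. The moduli spaces are proper over $\mathbb{A}^1$, so $\lambda$ times an invariant is a polynomial in $\lambda$. Homogeneity then bounds the power of $q$.

For a fixed power of $q$, localization \cite{GP} gives finitely many graphs, apart from the degrees $\beta$ at the vertices over $Y_0$. For $\beta\ne0$, such a vertex is an equivariant invariant of the projective toric variety $\PP(K_Y\oplus\cO)$. By \cite[Theorem 1.1]{Ir2}, for fixed genus and number of markings these invariants are bounded by $C^{|\beta|+1}$ at small equivariant parameters, uniformly in the powers of $\psi$. The vertex is an integral over stable maps to $Y$, so only powers of $\psi$ up to $X\cdot\beta+O(1)$ contribute. By homogeneity, the vertex has exponential growth in $\beta$ at $\lambda=-1$.

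The even cohomology is generated by divisors. Choose a homogeneous basis of polynomials in $p$ and $X-E$, and substitute the corresponding logarithmic derivatives $\nabla$. The resulting matrix is block triangular for the cohomological degree. Its diagonal blocks depend only on $\rho$ and equal the identity at $\rho=0$, so it is invertible.
\end{proof}

Each statement below involves finitely many correlators. Let $\cU$ be a domain $\{0<|\rho_i|<\varepsilon,\ q\neq0\}$ on which they converge. By \eqref{spec} it is an open subset of $\cB$. Every compact subset of $\cB$ is carried into $\cU$ by the scaling, since scaling sends $Q$ to $0$ and $q$ to $1$.

\subsection{Restriction to $X$}
The function
$$U(v)=v-\log(1+v/q)$$
has one critical point, $v=w$, and $U''(w)=1$. Denote the formal Gaussian expansion at this point by
$$\gs{f}=(2\pi z)^{-1/2}\int e^{-(U(v)-U(w))/z}f(v)\,dv=f(w)+O(z).$$
We write $\gs{\Pi}$ for the expansion of $v\mapsto\Pi(Q,v)$.

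Grade $\cH=H^*(X)((z))$ by giving $\phi z^i$, for $\phi\in H^{2j}(X)$, the degree $i+j-1$. Identify $H$ with the degree zero part by $\phi\mapsto(-z)^{1-j}\phi$. Then $\omega$ is the restriction of Givental's form.

Let $\Phi_X:\Lambda\to\cH$ be the fundamental solution, followed by three operations: restriction to $X$ and expansion at $z=0$, the quantum Riemann--Roch operator \cite{CG} which removes the twist by the normal bundle, and multiplication by $e^{U(w)/z}$. Constant factors $e^{\mathrm{const}/z}$ are omitted.

\begin{Lemma}\label{PhiX}
There is a constant series $\sigma\in\CC[[z]]^\times$ such that
$$\Phi_X(-z)=\sigma\gs{\Pi},\qquad \Phi_X\circ\nabla_\partial=\big(-z\partial+\partial U(w)\big)\circ\Phi_X .$$
\end{Lemma}

\begin{proof}
The second formula holds by definition. On $X$ we have $E=-1$. So the term of $\mathbf{I}$ with $n=X\cdot\beta+i$ vanishes for $i<0$. For $i\ge0$ its three new factors give $\binom{1/z}{i}/[1+X]_n$. Consider the formal integrals
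$$K_n=\int e^{-v/z}\,v^{(1+X)/z-n-1}dv,$$
expanded at $v=1$. Integration by parts gives $K_n=K_0/[1+X]_n$. Summing the binomial series, we obtain
$$-z\,K_0\,\mathbf{I}|_X=\int e^{-U(v)/z}\,\Pi(Q,v)\,dv .$$
Now $K_0$ is the Stirling series of $z^{(1+X)/z}\Gamma((1+X)/z)$. Up to the factor $\sqrt{2\pi z}$, this is the quantum Riemann--Roch operator for the normal weight $1+X$. The other normal line bundle is trivial and contributes the scalar $\sigma$.
\end{proof}

Multiplying $\Pi$ by a constant does not affect Theorem \ref{Gap}, so we assume $\sigma(0)=1$. For a vector field $\partial$, set
\begin{equation}\label{phid}
\phi_\partial=(\nabla_\partial-\partial U(w))1,\qquad\text{so that}\qquad\Phi_X(\phi_\partial)=\sigma\,\partial\gs{\Pi}.
\end{equation}
This image is $\partial\Pi$ plus terms of positive degree.

\subsection{The other formal solutions}
We write $\int_{v_i}$ for the formal expansion of an integral at its endpoint $v_i$.

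\begin{Lemma}\label{Li}
The formula
$$L_i(\sL1)=e^{U(v_i)/z}\,\sL\int_{v_i}e^{-U(v)/z}\,\Pi_{\delta_i}(Q,v)\,dv$$
defines a functional on the even part of $\Lambda$.
\end{Lemma}

\begin{proof}
Suppose $\sL1=0$. By analytic continuation we may assume that $w$ is close to $v_i$. Choose $\gamma$ such that $\Pi_\gamma-\Pi_{\delta_i}\log(v-v_i)$ is holomorphic. The integral in the statement is then a constant multiple of the integral of $e^{-U/z}\Pi_\gamma$ along a Hankel contour around $v_i$.

Apply $\sL$ under the integral sign, and remove the powers of $z$ by replacing $z\,dG$ with $G\,dU$. We get
$$\sL\int e^{-U/z}\,\Pi_\gamma\,dv=\int e^{-U/z}f(x)\,dx,\qquad U(v)-U(w)=x^2/2,$$
with the same $f$ for the Gaussian expansion at $w$ and the Hankel expansion at $v_i$. Near $x=0$, the only possible singularity of $f$ is at the point $x=r$ which corresponds to $v_i$.

By Lemma \ref{PhiX} the Gaussian expansion vanishes, so $f$ is odd. Since $f$ is regular at $-r$, it is regular at $r$. Hence the Hankel expansion vanishes.
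\end{proof}

The functionals $L_i$ and $\Phi_X$ are horizontal with exponents $U(v_i)$ and $U(w)$. Applying $q\partial_q$ to these exponents gives the distinct functions $v_1,\dots,v_N,w$. So the orthogonal complement of the block of $X$, which has rank $N$, is semisimple. A horizontal functional with exponent $U(v_i)$ is unique up to a factor in $\CC((z))$.

\section{Higher genus theory}

\subsection{Overview}
Localization writes $C^M$ as a graph sum whose vertices are the theory of $X$ and $N$ copies of the theory of a point. We modify the edges by a holomorphic term until none of them meets $X$. Since $C^M$ is holomorphic on all of $\cU$, the singularities of $F_g^P$ must then cancel those of the point vertices.

\subsection{Localization}
For $\mathbf{q}\in z\CC[[z]]$ with nonzero linear term, let $\KW(\mathbf{q})$ be the Witten--Kontsevich correlators on $\CC[[z]]$ with dilaton shift $\mathbf{q}$. The usual $\psi$ integrals correspond to $\mathbf{q}=-z$. Let $\sT$ be the tangent space to the cone of $X$ at $\Phi_X(-z)$. Let $C^X$ be the system on $\sT$ given by the derivatives of the descendant potentials of $X$ at this point.

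\begin{Prop}\label{loc}
There are constant series $\kappa_i\in\CC[[z]]^\times$ such that, with $\ell_i=\kappa_iz^{-2}L_i$, the map
$$\Phi=(\Phi_X,\ell_1,\dots,\ell_N):\Lambda[z^{-1}]\longrightarrow\cH\oplus\CC((z))^N$$
is a symplectic isomorphism taking $\Lambda$ to $\sT\oplus\CC[[z]]^N$. Moreover,
$$C^M=\Delta\cdot(C^X\oplus\KW),\qquad \KW=\bigoplus_i\KW(\ell_i(-z)),$$
where $\Delta$ is the propagator from the standard polarization of the target to the standard polarization of the source.
\end{Prop}

\begin{proof}
We work over an algebraic closure of the field of formal series in $(\rho,q)$, with the logarithms adjoined. Stabilize the domain of a $\CC^*$-fixed stable map. The connected subcurves over $X$ and $Y_0$ which survive are the vertices of a stable graph. The rest of the domain consists of rational trees, which form tails, legs and edges. The virtual normal bundle factors over these pieces.

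A vertex contributes the theory of its fixed component, twisted by the inverse Euler class of the normal bundle. The sum of the tails places this theory at the restriction of $-z\mathbf{I}$. The sums over legs and edges are read from the localization of the genus zero two-point series. After passing to ancestors, the leg term is the restriction of the fundamental solution and the edge term is \eqref{prop}. This is Givental's argument \cite{Gi2}, reviewed in \cite[Section 3]{Lho} and carried out for fixed components of positive dimension in \cite{CGT}. The contributions of the individual orbit covers play no role in it.

At $X$ we remove the twist by quantum Riemann--Roch \cite{CG}. The theory at $Y_0$ is semisimple by Lemma \ref{Li}. By Teleman's theorem \cite{Te}, it is obtained from $N$ point theories by a horizontal $R$-matrix. The propagators of these three steps add. The resulting $\ell_i$ are horizontal, so they are constant multiples of the $L_i$. The power of $z$ is fixed because $\ell_i(1)$ is invertible in $z$ and $L_i(1)$ has order $2$.
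\end{proof}

\subsection{The Calabi--Yau vertex}
Let $P$ be admissible, and choose $e\in P$ with $\Pi_e\ne0$. Define a polarization of $\cH$ with the standard odd part and with even part
$$\cP(P,e)=z^{-2}H[z^{-1}]\oplus z^{-1}e^\perp\oplus P\oplus\CC ze .$$
It is stable under $z^{-1}$. The standard polarization is $\cP(P_0,\mathrm{pt})$.

\begin{Lemma}\label{red}
In the polarization $\cP(P,e)$, the correlators $C^X_{g,n}$ with insertions of degree $\ge0$ depend only on the degree zero parts of the insertions. They are the derivatives of $F_g^P-\delta_{g,1}\log\Pi_e$.
\end{Lemma}

\begin{proof}
A Gromov--Witten invariant of $X$ vanishes unless the degrees of its insertions add up to zero. The point $\Phi_X(-z)$ is $\Pi$ plus terms of positive degree, and these change the propagators by terms of positive degree. They cannot contribute. So we may work at the point $\Pi$, where everything is graded. The first claim follows. For $(P_0,\mathrm{pt})$ the second claim follows from the divisor and dilaton equations.

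Change $P$ and keep $e$. The propagator is then the finite dimensional one, and it annihilates $d\Pi_e$. So the claim is preserved.

Next change $e$ to $e'$ and keep $P$. The propagator is the symmetric product of $z^{-1}\Pi$ with a vector $z\nu$, where $\nu\in P$ and $\Pi_\nu=0$. Both are primary insertions, that is, they lie in $\sT\cap z\cP(P,e)$, and the first is a multiple of the unit. The string and dilaton equations hold in every polarization stable under $z^{-1}$. Together with the degree constraint, they show that a vertex which meets an edge has genus zero and carries exactly one half-edge of each kind. So the only new graphs are cycles of genus zero vertices.

These cycles sum to $-\frac12\log J$, where $J$ is the Jacobian between the projections of $\sT$ along the two polarizations. Degrees $-1$ and $1$ each contribute $\Pi_{e'}/\Pi_e$ to $J$. Thus the genus one term changes by $-\log(\Pi_{e'}/\Pi_e)$, and the claim is preserved.

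Chains of these two moves through admissible pairs reach a Zariski dense set of pairs $(P,e)$. Both sides are rational in $(P,e)$, which proves the lemma.
\end{proof}

\subsection{Decoupling}
From now on we use $\cP(P,e)$ in Proposition \ref{loc}, and $\Delta$ denotes the corresponding propagator. Let $\Xi$ be the span of the linear forms
$$\omega(ze,\Phi_X(\cdot))\qquad\text{and}\qquad\omega(\gamma,\Phi_X(\cdot)),\quad\gamma\in P .$$
Its annihilator $\Lambda^0\subset\Lambda$ consists of the $\phi$ for which $\Phi_X(\phi)$ has positive degree.

Let $\Delta^\circ$ be any symmetric bivector which agrees with $\Delta$ on $\Xi$, and set $\Delta'=\Delta-\Delta^\circ$. Then $\Delta'$ is a bivector on $\Lambda^0$. Let $\phi_1,\dots,\phi_n$ be insertions such that $\Phi_X(\phi_j)$ is $\partial_j\Pi$ plus terms of positive degree. By Lemma \ref{red}, no edge of $\Delta'\cdot(C^X\oplus\KW)$ can meet a vertex of $X$. Therefore
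\begin{multline}\label{dec}
\big((-\Delta^\circ)\cdot C^M\big)_{g,n}(\phi_1,\dots,\phi_n)\\
=\partial_1\cdots\partial_n\big(F_g^P-\delta_{g,1}\log\Pi_e\big)+(\Delta'\cdot\KW)_{g,n}(\phi_1,\dots,\phi_n),
\end{multline}
where derivatives are taken in the period coordinates.

\begin{Lemma}\label{hol}
Suppose that the periods over $P$ are holomorphic local coordinates at a point of $\cU$, and that $\Pi_e\neq0$ there. Then $\Delta^\circ$ can be chosen holomorphic at this point.
\end{Lemma}

\begin{proof}
By Lemmas \ref{conv} and \ref{PhiX}, the forms in $\Xi$ are holomorphic on $\Lambda[z^{-1}]$. They are independent at the point, as one sees by evaluating them on $1$ and on the vectors \eqref{phid}.

A form $\xi\in\Xi$ is represented by a holomorphic vector $v$, a combination of $\Phi^{-1}(ze)$ and the $\Phi^{-1}(\gamma)$. Since $ze$ and $\gamma$ lie in $\cP(P,e)$, formula \eqref{prop} shows that $-\Delta(\xi)$ is the nonnegative part of $v$ in $z$. So $\Delta(\xi)$ is holomorphic. Choose a basis $\xi_i$ of $\Xi$ and holomorphic vectors $n_i$ with $\xi_i(n_j)=\delta_{ij}$. We may take
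$$\Delta^\circ=\sum_i\big(n_i\otimes\Delta(\xi_i)+\Delta(\xi_i)\otimes n_i\big)-\sum_{i,j}\Delta(\xi_i,\xi_j)\,n_i\otimes n_j .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{Gap}(i)}
In \eqref{dec} take the single insertion $\Phi^{-1}(\sigma\partial\gs{\Pi},0)$. The last term vanishes. So $\partial(F_g^P-\delta_{g,1}\log\Pi_e)$ equals the left side, which is built from $C^M$ and the periods alone.

For $P=P_0$ this shows that the formal series $\partial F_g^{P_0}$ is a quotient of convergent series. Hence it converges. The restriction of $\Phi^{-1}$ to $\cH$ is the adjoint of $\Phi_X$, so our insertion is holomorphic off $\cD$. By Lemma \ref{hol}, the left side is holomorphic at every point of $\cU\setminus\cD$ where $P$ is admissible. By the identity theorem, the resulting form $dF_g^P$ is independent of $e$ and $\Delta^\circ$, and the rule \eqref{prop} continues to hold. For $g\ge2$, homogeneity recovers $F_g^P$ from its differential.

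Finally, any path in $\cB\setminus\cD$ can be scaled into $\cU$, and the $F_g^P$ are homogeneous. \qed

\subsection{The colliding vertex}
Identity \eqref{dec} now continues analytically. Fix a general point of $\cD\cap\cU$, say $w=v_1$, and a frame $P\ni\delta=\delta_1$ admissible there. Let $\cO$ be the ring of holomorphic germs at this point. The functionals $\ell_2,\dots,\ell_N$ are holomorphic.

As in Lemma \ref{Li}, write $U(v)-U(w)=x^2/2$, and let $x=r$ correspond to $v_1$. Then $r$ is a local equation of $\cD$. Define
$$\ee(z)=e^{r^2/2z}\int_re^{-x^2/2z}dx=\sum_{j\ge0}(-1)^j(2j-1)!!\,\frac{z^{j+1}}{r^{2j+1}} .$$
Give $r$ weight $1$ and $z$ weight $2$. Then $\ee$ has weight $1$. It is divergent, hence not rational. Comparing terms of lowest weight shows that $1$ and $\ee$ are independent over $\cO((z))$.

\begin{Lemma}\label{str}
We have $\ell_1=\sA+\sB\,\ee$, where $\sA$ and $\sB$ are $z$-linear functionals with coefficients in $\cO((z))$. They have the following properties.
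\begin{enumerate}
\item[(a)] There is a unit $\alpha\in\cO$ such that $\tau_0=\alpha r$ is a constant multiple of $\Pi_\delta$ and
$$\ell_1(-z)\in\alpha\,(r\ee/z-1)+z\,\cO[[z]]+\ee\,\cO[[z]] .$$
\item[(b)] If $\Phi_X(\phi)$ has degree $\ge0$ and $\omega(\delta,\Phi_X(\phi))=0$, then $\sA(\phi)$ and $\sB(\phi)$ have no pole at $z=0$.
\item[(c)] The map $(\sA,\sB,\ell_2,\dots,\ell_N)$ sends the holomorphic sections of $\Lambda^0$ onto $\cO[[z]]^{N+1}$.
\item[(d)] Each $(\ell_i\otimes\ell_j)\Delta'$ is a combination of $1$, $\ee(z)$, $\ee(z')$ and $\ee(z)\ee(z')$ over $\cO[[z,z']]$. The series $\ee$ occurs only at an index equal to $1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Repeated integration by parts gives
$$L_1(1)=\gs{\Pi_\delta}\,\ee+zG,\qquad G\in\cO[[z]].$$
If $\Pi_\delta\,dv=(x-r)n(x)\,dx$, the constant terms of $\gs{\Pi_\delta}$ and $G$ are $-rn(0)$ and $n(0)$. This proves (a), with $\alpha=\kappa_1(0)n(0)$.

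Differentiating $\int_re^{-x^2/2z}dx$ produces only multiples of $e^{-r^2/2z}$. So applying $\sL$ gives the decomposition of $\ell_1$. By Lemma \ref{PhiX}, if the even part of $\Phi_X(\phi)$ is $\sum_dz^d\phi_d$ with $\phi_d\in H$, then
\begin{equation}\label{B}
\sB(\phi)=-\kappa_1\sigma^{-1}\sum_dz^{d-1}\omega(\delta,\phi_d).
\end{equation}
This proves (b) for $\sB$, and hence for $\sA=\ell_1-\sB\ee$.

For (c), choose a vector field $\partial$ with $\partial q=0$ and $\partial v_1\ne0$. The sections $\nabla_\partial^21$ and $z\nabla_\partial1$ lie in $\Lambda^0$. At $z=0$, the value of $\sA$ on the first is the unit $\kappa_1(0)(\partial v_1)^2\,\partial_v\Pi_\delta(v_1)$. On the second, $\sA$ vanishes at $z=0$ and $\sB$ is the unit $-\kappa_1(0)\,\partial\Pi_\delta$. For $j\ge2$, the vector adjoint to $\ell_j$ is a holomorphic section of $\Lambda^0$. On it $\ell_j$ equals $1$ and the other functionals vanish. These $N+1$ sections give an invertible matrix over $\cO[[z]]$.

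For (d), let $\phi_\mu$ and $\phi^\mu$ be dual bases of the cohomology of $M$. Formula \eqref{prop} is the usual edge term,
$$(\ell_i\otimes\ell_j)\Delta=\frac{\delta_{ij}-\sum_\mu\ell_i(\phi_\mu)(z)\,\ell_j(\phi^\mu)(z')}{z+z'} .$$
By \eqref{B}, both $\sB$ and $\sA-\ell_1$ factor through $\Phi_X$. So the formula also holds with $\sA$ in place of $\ell_1$ in the first slot, and with $\sB$ in the first slot if $\delta_{ij}$ is omitted. Substitute $\ell_1=\sA+\sB\ee$ in the second slot. By the independence of $1$ and $\ee$, the two parts of each numerator vanish separately on $z+z'=0$.

This gives the required form for $\Delta$, except that the coefficients may have poles in $z$ and $z'$. The same is true for the holomorphic $\Delta^\circ$, and so for $\Delta'$. Since $\Delta'$ is a bivector on $\Lambda^0$, part (b) and independence show that the coefficients have no pole in $z$. By symmetry they have none in $z'$.
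\end{proof}

\subsection{Proof of Theorem \ref{Gap}(ii)}
Let $(\tau_0,a_1,\dots,a_h)$ be period coordinates for $P$.

\subsubsection{The polar part is a monomial}
Let $\partial=\partial/\partial a_i$. By (b) and (c) of Lemma \ref{str}, we can subtract from $\phi_\partial$ a holomorphic section of $\Lambda^0$ so that all $\ell_j$ vanish on the difference. Inserting the difference in \eqref{dec} shows that $\partial F_g^P/\partial a_i$ is holomorphic for $g\ge1$. For $g\geq2$, homogeneity then shows that
\begin{equation}\label{euler}
\tau_0\,\frac{\partial F_g^P}{\partial\tau_0}-(2-2g)F_g^P\in\cO .
\end{equation}
By \eqref{dec}, $F_g^P$ is meromorphic. So its polar part is a constant multiple of $\tau_0^{2-2g}$.

\subsubsection{The coefficient}
By Lemma \ref{str}(a) and the dimension constraint, a genus $g$ correlator of $\KW(\ell_1(-z))$ with insertions of weights at least $w_j$ has order at least $2-2g+\sum w_j$ in $r$. By Lemma \ref{str}(d), all half-edges have weight at least $0$. The other vertices are holomorphic.

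Take $n=0$ in \eqref{dec}. Every graph with an edge has a pole of order less than $2g-2$. Hence the polar part of $F_g^P$ is $-\mathsf{c}_g\tau_0^{2-2g}$, where $\mathsf{c}_g$ is the genus $g$ Witten--Kontsevich potential at
$$\mathbf{q}=-z\sum_{j\ge0}(-1)^j(2j+1)!!\,z^j .$$
By \cite[Section 2]{KN}, $\mathsf{c}_g$ is the free energy of the Bessel curve $x=\zeta^2/2$, $y=\zeta/(\zeta^2+1)$. By \cite{IKT} this is
$$\mathsf{c}_g=(-1)^g\frac{B_{2g}}{2g(2g-2)} .$$
For instance $\mathsf{c}_2=105\langle\tau_4\rangle-45\langle\tau_2\tau_3\rangle+\frac92\langle\tau_2^3\rangle=-\frac1{240}$. We obtain \eqref{gap} for $g\ge2$, with $\tau=\sqrt{-1}\,\tau_0$.

\subsubsection{Genus zero and one}
For $\partial=\partial/\partial\tau_0$, Lemma \ref{str}(a) and \eqref{B} give
$$\ell_1(\phi_\partial)\in\ee/z+\cO[[z]]+\ee\,\cO[[z]],\qquad \ee/z=r^{-1}-zr^{-3}+\cdots .$$
Modulo $\cO$, the correlators of $\KW(\ell_1(-z))$ are
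$$\langle\ee/z,\ee/z,\ee/z\rangle_0=\frac1{\tau_0},\qquad\langle\ee/z\rangle_1=\frac{3-1}{24\,\tau_0}.$$
All other contributions to the last term of \eqref{dec} are holomorphic, by the order estimate. So $\partial^3F_0^P=-1/\tau_0$ and $\partial F_1^P=-1/(12\tau_0)$ modulo $\cO$. This is \eqref{gap} for $g=0,1$. \qed

\section{Argyres--Douglas points}

\subsection{Overview}\label{SecTR}
We first match the two sides of \eqref{Fact} in genus zero. In higher genus, both sides change in the same way with the frame and have the same poles along $\cD$. Their difference then extends over $b_0$ and defines $R_g$.

We recall the local theory. Give $x$ weight $1$, so that $c_j$ has weight $k+1-j$ and $y\,dx$ has weight $\nu=(k+3)/2$. In the expansion of $y$ at infinity, let $t_i$ be the coefficient of $x^{(k-1)/2-i}$. For odd $k$, let $m$ be the coefficient of $x^{-1}$. Let $u_i$ be a multiple of the coefficient of $x^{i-(k+3)/2}$. The weights of $t_i$, $m$ and $u_i$ are
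$$i+1<\nu,\qquad\nu,\qquad 2\nu-i-1>\nu .$$
These functions are related to $c$ by a triangular polynomial change of variables. Let $a^D$ be the periods dual to $a$. By the bilinear relations, we can normalize $u$ so that at fixed $m$,
\begin{equation}\label{sg}
dF_0^{\TR}=a^D\cdot da+u\cdot dt,\qquad\text{and hence}\qquad da^D\wedge da=dt\wedge du .
\end{equation}
We use the following facts, with the signs for which the Gaussian curve has the free energies \eqref{gap}.
\begin{enumerate}
\item[(T1)] For fixed $(t,m)$, the $F_g^{\TR}$ form a wave function. In each frame the Bergman kernel is normalized on that frame \cite{EO,EMO}. For $g\geq2$, $F_g^{\TR}$ has weight $(2-2g)\nu$.
\item[(T2)] Near a curve with one node, in an admissible frame containing the vanishing cycle, \eqref{gap} holds modulo functions holomorphic in all parameters.
\end{enumerate}
For $g\ge2$, (T2) is the main theorem of \cite{CCFZ}. It is stated there for integral frames. The other frames follow from (T1), since the propagator is holomorphic and annihilates $d\tau$. For $g=0$ it is the Picard--Lefschetz formula. For $g=1$ it follows from $F_1^{\TR}=-\frac12\log\det(\partial a/\partial u)-\frac1{12}\log\mathrm{disc}$.

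\subsection{Proof of Theorem \ref{Main}(i)}

\subsubsection{The vanishing periods}
Write $f_c$ for the polynomial defining $\Sigma_c$. By versality, there is a submersion $c$ such that the mirror is locally $x_1x_2=y^2-f_c(x)$. Integrate the volume form over the circle acting on $(x_1,x_2)$, apply Stokes' theorem, and reduce modulo exact forms \cite{AGV}. The vanishing periods become the periods of
$$\eta\,y\,dx,\qquad\eta=\sum_{j=0}^{k-1}\eta_j(b)\,x^j,\qquad\eta_0(b_0)\ne0,$$
with $\eta_j$ holomorphic.

We remove $\eta$ by Moser's method, as in the isochore deformation theorem \cite{Ga}. For $0\le j<k$, let $\xi_j$ be the vector field on $\CC^k$ such that $\xi_jf_c$ is the remainder of $x^jf_c$ modulo $f_c'$. These fields are tangent to the discriminant and vanish at $c=0$. Lift them to $\cB$ by a local product structure. Integration by parts expresses $\xi_j(x^iy\,dx)$ in the forms $x^ny\,dx$, $n<k$. Modulo exact forms and the ideal of $c=0$, the result is
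$$\xi_j(x^iy\,dx)=\Big(\frac12+\frac{i+j+1}{k+1}\Big)x^{i+j}y\,dx,$$
where the right side is zero for $i+j\ge k$.

Set $\eta_\theta=(1-\theta)\eta_0(b_0)+\theta\eta$ for $0\le\theta\le1$. At $b_0$, the matrix of the forms $\xi_j(\eta_\theta\,y\,dx)$ is triangular with nonzero diagonal. So some holomorphic combination $\xi_\theta$ of the $\xi_j$ makes $(\partial_\theta+\xi_\theta)(\eta_\theta\,y\,dx)$ exact. Its flow fixes $b_0$, preserves $\cD$, and reduces us to constant $\eta$.

Finally we rescale $c$ by its weights. This adjusts the constant so that both the periods and the symplectic forms agree. The periods of $y\,dx$ on the $k$ vanishing cycles are independent \cite{AGV}, so $\dim V=k$. The radical $V_0=V\cap V^\perp$ is zero for even $k$. For odd $k$ it is a line with period $m$, and it lies in $P''$.

\subsubsection{The coordinates}
The periods over $V^\perp$ are single valued near $b_0$, and holomorphic at general points of $\cD$. By Hartogs' theorem they are holomorphic at $b_0$. On a level set of $m$, they pull back the symplectic form of $V^\perp/V_0$ to a holomorphic $2$-form $\omega''$. Since $\Pi$ is Lagrangian, \eqref{sg} gives
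\begin{equation}\label{lag}
dt\wedge du+\omega''=0 .
\end{equation}

Let $K\subset T_{b_0}\cB$ be the kernel of $du$ and $dm$. Suppose that $\xi\in K$ annihilates all periods over $V^\perp$. Contracting \eqref{lag} with $\xi$ gives $dt(\xi)=0$. So $\xi$ is tangent to the $A_k$ stratum, and $\xi=0$ by condition (b) of Section \ref{SecIntroAD}. Thus $K$ embeds in the dual of $V^\perp/V_0$, as a subspace of half the dimension. A general $P''/V_0$ pairs perfectly with it. Hence $(u,s)$ are coordinates at $b_0$. \qed

\subsection{Proof of Theorem \ref{Main}(ii)}
We work on a small polydisc in the coordinates $(u,s)$. We call the level sets of $s$ \emph{leaves}.

\subsubsection{Genus zero}
The form $\omega''$ vanishes on the leaves, because $P''/V_0$ is Lagrangian. By \eqref{lag}, $t\cdot du$ is closed on each leaf. So there is a holomorphic function $R_0(u,s)$ with
$$t=\partial R_0/\partial u .$$
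Along a leaf, \eqref{sg} gives
$$d\big(F_0^{\TR}-u\cdot t+R_0\big)=a^D\cdot da=dF_0^P .$$
At fixed $(a,s)$, the critical point equations for the exponent of \eqref{Fact} are
$$u=\partial F_0^{\TR}/\partial t,\qquad t=\partial R_0/\partial u .$$
They are solved by the values of $(t,u)$ at the given point of $\cB$. This proves \eqref{Fact} in genus zero.

The kernel of the Hessian consists of the tangent vectors to the leaf with $da=0$. So the critical point is nondegenerate when $P$ is admissible. The right side of \eqref{Fact} is therefore defined for any holomorphic $R_1,R_2,\dots$. Denote its genus $g$ term by $\widetilde F_g^P$. This term is $R_g(u,s)$ plus an expression in $R_0,\dots,R_{g-1}$ and the $F^{\TR}$.

\subsubsection{Change of frame}
Call $P'$ \emph{good} at a point if it gives an admissible frame for both $X$ and $\Sigma_c$. By \eqref{sg}, $(a,a^D)$ are Darboux coordinates on a level set of $m$ in $\CC^k$, off the discriminant. Both the image of the leaf and the level set of $t$ are Lagrangian there. So a general $P'$ is good at any given point off $\cD$.

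A change of $P'$ fixes $P''$. Its propagator therefore annihilates $ds$, and it acts on $Z^P$ by a Fourier transform in $a$ alone. By (T1) it acts on $Z^{\TR}$ by the same transform. This transform commutes with the formal integral over $(t,u)$. Hence $F_g^P$ and $\widetilde F_g^P$ obey the same rule under a change of $P'$.

\subsubsection{Poles}
We claim that, at all points of a dense Zariski open subset of $\cD$, some good frame contains $\delta$. The discriminant of $f_c$ has weight $k(k+1)$, so its term of lowest degree is a multiple of $c_0^k$. Also $c_0$ is a multiple of $u_1$ up to terms of higher degree. Hence $\cD$ does not contain the $u_1$-axis of the leaf through $b_0$. So $\cD$ is finite over the remaining coordinates, and the leaves are transverse to it outside a proper analytic subset. The same holds for the level sets of $(t,m)$.

At such a point $\tau$ is a local equation of $\cD$. Take it as one of the periods $a$, and subtract $\tau\log\tau$ from its dual period. This gives holomorphic Darboux coordinates. Since $d\tau$ is nonzero on both Lagrangians, a general frame containing $\delta$ is transverse to both. This proves the claim.

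In such a frame, (T2) writes $\log Z^{\TR}$ as the sum of the terms \eqref{gap} and a series of holomorphic functions of $(a,m,t)$. The terms \eqref{gap} do not depend on $t$, so they come out of the integral. The remaining integral has a holomorphic integrand and an invertible Hessian. Thus $\widetilde F_g^P$ satisfies \eqref{gap}. So does $F_g^P$, by Theorem \ref{Gap}. The two functions $\tau$ agree up to sign, because the genus zero terms agree.

\subsubsection{Induction}
Let $g\ge1$. Suppose $R_0,\dots,R_{g-1}$ have been chosen so that \eqref{Fact} holds in genus less than $g$ for every good frame. Set $R_g=0$ for the moment, and consider
$$G=F_g^P-\widetilde F_g^P .$$
The change of $F_g^P$ under a change of frame is a graph sum in the potentials of lower genus. The same graph sum gives the change of $\widetilde F_g^P$. So $G$ does not depend on $P'$.

The local monodromy fixes $P''$ pointwise and permutes the $P'$. By Theorem \ref{Gap}(i) and (T1), $G$ is therefore a single valued holomorphic function off $\cD$. By the previous step it extends across $\cD$ outside a subset of codimension two. By Hartogs' theorem it is holomorphic on the polydisc. For $g=1$ we apply this argument to the closed form $dG$ and integrate.

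Since $(u,s)$ are coordinates, we can define $R_g(u,s)=G$. Then \eqref{Fact} holds in genus $g$. \qed

\subsection{Proof of Corollary \ref{DS}}
Expand \eqref{Fact} at the critical point given by $b_\epsilon$. Rescale $a,m,t,u$ by their weights, and $\hbar$ by $\epsilon^\nu$. By (T1), the factor $Z^{\TR}$ is unchanged up to a constant. So is $u\cdot t/\hbar^2$.

The derivative $\partial_{u_{i_1}}\cdots\partial_{u_{i_n}}R_g$ is bounded near $b_0$. After rescaling it is multiplied by $\epsilon$ to the power
$$(2g-2)\nu+\mathrm{wt}(u_{i_1})+\dots+\mathrm{wt}(u_{i_n}).$$
Since $\mathrm{wt}(u_i)>\nu$, this power is positive unless $(g,n)$ is $(0,0)$, $(0,1)$ or $(1,0)$. These three terms do not occur in the graph sums of genus at least $2$.

In the limit the exponent is linear in $u$. Its Hessian is invertible, so $P$ is admissible at $b_\epsilon$ for small $\epsilon$. The integral over $u$ becomes a delta function in $t$, and the integral equals $Z^{\TR}$ at $c$. As $(2g-2)\nu=(k+3)(g-1)$, the corollary follows. \qed

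\subsection{Examples}\label{SecEx}
Suppose that condition (a) of Section \ref{SecIntroAD} holds with $k=h$. The $A_k$ stratum is then an orbit of the scaling. So (b) only asks that some invariant period be nonzero at $b_0$. The singularity is canonical, so the volume form extends to a nonzero holomorphic $3$-form on a smooth projective model of the singular mirror. Such a form has a nonzero period on a cycle in the smooth locus. This cycle is invariant, and (b) follows.

\subsubsection{A cusp}
Let $Y$ be the blow-up of $\PP^4$ at a point. Then $h=2$, and $X$ is the blow-up of a quintic at a triple point. After rescaling the variables, one member of the mirror family is
$$8(x_1+x_2+x_3+x_4)+\frac3{x_1x_2x_3x_4}-5\,x_1x_2x_3x_4=30 .$$
The critical points lie on the diagonal $x_i=\zeta$, and the Hessian is nondegenerate in the transverse directions. On the diagonal we get
$$32\zeta+3\zeta^{-4}-5\zeta^4-30 .$$
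This function has a triple zero at $\zeta=1$ and no other multiple zero. Its monomials span the $2$-jets at $1$, so the unfolding is versal. This is an Argyres--Douglas point of type $A_2$, and $\epsilon^{5(g-1)}F_g^P$ converges to the Painlev\'e I free energy.

\subsubsection{An $A_3$ point}
Let $Y=\PP(\cO\oplus\cO(1,1))$ over $\PP^1\times\PP^2$, so that $h=3$. Eliminating the three variables of the base, in which the Hessian is nondegenerate, reduces $W_Q-w$ to a Laurent polynomial in one variable with exponents $6,3,2,0,-6$. The member
$$6\zeta^6-64\zeta^3+81\zeta^2-24+\zeta^{-6}$$
has a zero of order four at $\zeta=1$ and no other multiple zero. Its monomials span the $3$-jets at $1$. This is an Argyres--Douglas point of type $A_3$.

\end{document}
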